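\documentclass[11pt]{article}

\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{times}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{observation}[lemma]{Observation}

\newcommand{\tildeO}{{\tilde{O}}}
\newcommand{\etal}{et~al.}
\newcommand{\myparagraph}[1]{{\medskip\noindent\textbf{#1}}}
\newcommand{\myitparagraph}[1]{{\medskip\noindent\textit{#1}}}
\newcommand{\braced}[1]{{\left\{ {#1} \right\}}}
\newcommand{\ceil}[1]{{\lceil {#1} \rceil}}
\newcommand{\suchthat}{{\;:\;}}
\newcommand{\inneighbors}{\textit{NB}^{-}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\RoundRobin}{{\textsc{RoundRobin}}}
\newcommand{\Spread}{{\textsc{Spread}}}
\newcommand{\Relay}{{\textsc{Relay}}}
\newcommand{\FindMissing}{{\textsc{FindMissing}}}
\newcommand{\DoublingGossip}{{\textsc{DoublingGossip}}}
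\newcommand{\LearnNeighbors}{{\textsc{LearnNeighbors}}}
\newcommand{\MI}{{\textsf{MI}}}

\title{An Almost-Linear-Time Gossiping Protocol for Ad-Hoc Radio Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider deterministic gossiping (all-to-all communication) in ad-hoc radio networks, that is, in strongly
connected directed graphs of unknown topology in which simultaneous transmissions collide.
For graphs with $n$ vertices, the best known running time has been $\tildeO(n^{4/3})$ since the 2004 work of
Gasieniec, Radzik and Xin. Recently, Wu and Chrobak obtained time $\tildeO((mn)^{3/5})$ for graphs with $m$ edges.
We give a protocol that runs in time $n\cdot 2^{O(\sqrt{\log n})} = n^{1+o(1)}$ on all graphs,
even if the vertex labels come from a range of polynomial size. The exponent $1$ is optimal.
Whether time $\tildeO(n)$ is possible remains open. We show that this is equivalent to the same question for
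a simpler task, in which the vertices must agree on a string that none of them holds.
\end{abstract}


\section{Introduction}
\label{sec: introduction}

The two basic ways to disseminate information in a network are broadcasting and gossiping.
Broadcasting carries one message from its source to every other vertex. In gossiping all vertices are sources:
each starts with a \emph{rumor}, and each has to learn the rumors of all the others.

This paper is about deterministic gossiping in the \emph{ad-hoc radio network} model of
Chlebus~\etal~\cite{Chlebus02}. The network is a strongly connected directed graph on $n$ vertices with distinct labels.
A transmission travels along all edges leaving the sender, but a vertex hears it only if
none of its other in-neighbors transmits at the same time. Collisions cannot be told apart from silence, and
the vertices start with no knowledge of the edges. Messages can be arbitrarily long, so the
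whole difficulty lies in deciding who transmits when.

Deterministic broadcasting in this model is well understood. Chrobak, Gasieniec and Rytter~\cite{CGR02} solved it in time
$O(n\log^2 n)$, and later protocols~\cite{DeMarco10,CzumajDavies16} come within
doubly-logarithmic factors of the $\Omega(n\log n)$ lower bound~\cite{Bruschi97,Chlebus02}.

For gossiping, a polynomial gap has persisted. Time $\tildeO(n^{3/2})$\footnote{%
The notation $\tildeO()$ suppresses factors that are polylogarithmic in $n$. All logarithms are binary.}
was achieved in~\cite{CGR02}, and in 2004 Gasieniec, Radzik and Xin~\cite{GRX04} lowered it to $\tildeO(n^{4/3})$.
Since then, only the polylogarithmic factor of this bound has been improved~\cite{Kuschner24}.
All known lower bounds are within polylogarithmic factors of $n$.

Better bounds are known for restricted graphs. If the in-degrees are at most $\Delta$, then gossiping takes time
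$\tildeO(\Delta n)$~\cite{GRX04}, or time $\tildeO(D\Delta^{3/2})$ when the diameter is $D$~\cite{GasieniecLingas02}.
The work closest to ours is that of Wu and Chrobak~\cite{WuChrobak26}, who gave an $\tildeO((mn)^{3/5})$-time
protocol for graphs with at most $m$ edges, and an $\tildeO(\Delta^{1/2}n)$-time protocol for $\Delta$-regular graphs.


\myparagraph{Our contributions.}
We show that gossiping can be solved in almost linear time, with no assumption on the number of edges, the degrees or the diameter.

\begin{theorem}\label{thm: main}
Fix $c\ge 1$. In ad-hoc radio networks with $n$ vertices and labels from a range of size at most $n^c$,
gossiping can be solved deterministically in time $n\cdot 2^{O(\sqrt{\log n})}$.
\end{theorem}

A directed cycle requires $n-1$ steps, so Theorem~\ref{thm: main} determines the complexity of gossiping to be $n^{1+o(1)}$.
It improves on the bound of~\cite{GRX04}, and on the $\tildeO((mn)^{3/5})$ bound of~\cite{WuChrobak26} for every $m$,
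since strong connectivity forces $(mn)^{3/5}\ge n^{6/5}$. It also answers two questions raised in~\cite{WuChrobak26}:
the $n^{4/3}$ barrier can be broken with polynomially large labels, and time $\tildeO(m)$ is achievable when the average
degree is $n^{\epsilon}$, for any fixed $\epsilon>0$.

The proof goes through the following \emph{missing item problem}. Every vertex holds a set of $\ell$-bit strings,
and all vertices have to output one and the same $\ell$-bit string that is in none of these sets.
Section~\ref{sec: missing item} solves this problem by a short recursion that, given long enough strings, never needs to collect the sets.
Theorem~\ref{thm: main} is obtained by combining this recursion with our second result.

\begin{theorem}\label{thm: reduction}
Let the labels be as in Theorem~\ref{thm: main} and let $\ell\ge 4\log n$. Suppose that the missing item problem with fewer than
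$n^4$ distinct strings, each of length $\ell$, can be solved deterministically in time $T$.
Then gossiping can be solved deterministically in time $O(T\log n + \ell^2 n\log^3 n)$.
\end{theorem}

Conversely, gossiping solves the missing item problem with $\ell = \ceil{4\log n}$, because it lets every vertex learn all the sets.
So gossiping is possible in time $\tildeO(n)$ if and only if this holds for the missing item problem with some polylogarithmic $\ell \ge 4\log n$.
We do not decide whether it is.

Theorem~\ref{thm: reduction} is proved in Section~\ref{sec: main protocol} for labels of magnitude $O(n)$, and extended to larger labels
in Section~\ref{sec: large labels}. The idea is to start from a randomized protocol in which each vertex can tell, in advance, which random seeds
would fail for it. We arrange for only polynomially many seeds to be rejected, and a missing item is then a seed that works for everybody.


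\myparagraph{Other related work.}
With randomization, gossiping has long been known to take time $\tildeO(n)$~\cite{CGR04,LiuPrabhakaran02,CzumajRytter06}.
Deterministic protocols for large labels were studied in~\cite{GPPR07,GRX04}, and information gathering in graphs that
need not be strongly connected in~\cite{CCG21}.

Several of our tools come from earlier work. Limited broadcasting is from~\cite{CGR02}, and running it from randomly chosen
vertices underlies the randomized protocol in~\cite{CGR04}. We resolve contention with transmission probabilities that decrease geometrically, as
Bar-Yehuda, Goldreich and Itai do~\cite{BGI92}, and we hit long shortest paths with random vertices, as Ullman and Yannakakis do~\cite{UY91}.
Replaying a fixed sequence of transmissions appears in~\cite{GRX04}.
Applying a selector to the names of messages, with a second selector resolving contention among their holders, appears in
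Protocol~\textsc{TripleSel} of~\cite{WuChrobak26}. Our table of seeds is a standard random disperser~\cite{Sipser88}; see also~\cite{Newman91}.

In other distributed models, good seeds are found by the method of conditional expectations~\cite{CPS16}. That method needs sums over all
vertices, which earlier radio protocols cannot compute fast enough.
The term ``missing item'' is taken from the streaming literature~\cite{Stoeckl23}.
Our recursion on pairs is reminiscent of the proof of the weak pigeonhole principle by Paris, Wilkie and Woods~\cite{PWW88}.
All the facts we use are proved below.


\section{Preliminaries}
\label{sec: preliminaries}

\myparagraph{Ad-hoc radio networks.}
The network is a strongly connected directed graph $G=(V,E)$. We write $\inneighbors(v)$ for the set of in-neighbors of $v$ and
$d(u,v)$ for the length of a shortest path from $u$ to $v$. The rules of the model are as follows.
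\begin{itemize}
\item Vertices have distinct labels from $[N]=\braced{0,1,\ldots,N-1}$, and we identify each vertex with its label.
\item At the start, a vertex knows only its label, its rumor, $N$, and a bound $n\ge |V|$, where $n\le N\le n^c$.
(In the basic model, where $N=O(|V|)$, one takes $n=N$.)
\item Time proceeds in synchronous steps, and all vertices start together. In each step a vertex either transmits or listens.
\item A listening vertex receives a message if exactly one of its in-neighbors transmits. Otherwise it receives nothing.
\item Message size and local computation are unrestricted.
\end{itemize}
Since $n$ is only an upper bound, we may assume that it exceeds a suitable constant depending on $c$.
Each of our procedures runs for a number of steps that all vertices know beforehand, so procedures can be executed one after another.
When we show that some combinatorial object exists, all vertices use the lexicographically first such object.


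\myparagraph{Selectors.}
A set $Q$ \emph{isolates} $z$ from a set $X$ if $Q\cap X=\braced{z}$. A sequence of sets isolates $z$ from $X$ if one of its members does.
A \emph{random set of density $p$} contains each element of the universe independently with probability $p$.

\begin{observation}\label{obs: isolation}
Let $Z\subseteq X$ and $|X|\le k$. A random set of density $1/(2k)$ isolates some element of $Z$ from $X$ with
probability at least $|Z|/(4k)$.
\end{observation}

Indeed, with $p=1/(2k)$ this probability is $|Z|\,p\,(1-p)^{|X|-1}\ge |Z|\,p\,(1-kp)$.

For integers $1\le q\le k$, a \emph{$(k,q)$-selector} is a sequence of sets that, for each $X$ with $|X|\le k$,
isolates from $X$ all but at most $q-1$ of its elements. Up to notation, the next lemma is due to De Bonis, Gasieniec and Vaccaro~\cite{DGV03}.

\begin{lemma}\label{lem: selectors}
Over a universe of size $U\ge 2$ there is a $(k,q)$-selector of length $O((k^2/q)\log U)$.
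\end{lemma}

\begin{proof}
Take $L$ independent random sets of density $1/(2k)$. There are at most $(4U)^k$ pairs $Z\subseteq X$ with $|Z|=q$ and $|X|\le k$.
For each pair, the probability that no element of $Z$ is isolated from $X$ is at most $e^{-Lq/(4k)}$, by Observation~\ref{obs: isolation}.
The union bound is below $1$ once $L>(4k^2/q)\ln(4U)$.
\end{proof}


\myparagraph{Limited broadcasting.}
We need a version of the limited broadcast of~\cite{CGR02} that allows many sources, so we include a proof.

\begin{lemma}\label{lem: spread}
For each integer $1\le s\le n$ there is a procedure $\Spread(s)$, with running time $O(s\log^2 n)$, that has the following properties.
Suppose that some vertices, called sources, start with one message each.
\begin{enumerate}
\item[(i)] Every message received during $\Spread(s)$ is the message of some source.
\item[(ii)] If there is at least one source and all sources have the same message, then at the end at least $\min(s,|V|)$ vertices have this message.
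\end{enumerate}
\end{lemma}

\begin{proof}
Call a vertex \emph{informed} if it is a source or has received a message. An informed vertex only ever transmits the first message it had,
and the other vertices only listen. This gives (i).

We describe the procedure with separate channels $i=0,1,\ldots,\ceil{\log s}$. Interleaving them on one channel costs a factor of $O(\log n)$.
By Lemma~\ref{lem: selectors} there is $\Lambda=O(\log n)$ such that, for each $i$, there is a
$(2^{i+1},\ceil{2^{i-3}})$-selector over $[N]$ of length $2^i\Lambda$. Channel~$i$ is cut into blocks of $2^i\Lambda$ steps.
In the $t$-th step of a block, a vertex transmits if it was informed when the block began and belongs to the $t$-th set of this selector.
The procedure runs for $36s\Lambda$ steps.

To prove (ii), call an informed vertex \emph{finished} if all its out-neighbors are informed, and let the \emph{frontier} consist of
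the informed vertices that are not finished. Let $\Phi$ be the number of informed vertices plus the number of finished vertices.
Consider a moment when fewer than $\min(s,|V|)$ vertices are informed. By strong connectivity, the size $f$ of the frontier
satisfies $1\le f<s$. Choose $i$ with $2^{i-1}<f\le 2^i$. The next full block on channel~$i$ ends within $2^{i+1}\Lambda<4f\Lambda$ steps.
We claim that by then $\Phi$ grows by at least $f/4$.

This is clear if $\Phi$ grows by $f/2$ before the block begins. Otherwise, the frontier $X$ at the beginning of the block
satisfies $f/2<|X|<3f/2\le 2^{i+1}$. The selector leaves fewer than $2^{i-3}<f/4$ elements of $X$ unisolated, so it isolates more than $f/4$ of them.
Every vertex that transmits in this block and has an uninformed out-neighbor lies in $X$. Hence an isolated vertex of $X$ is
heard by all its uninformed out-neighbors and becomes finished. This proves the claim.

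Apply the claim repeatedly until $\min(s,|V|)$ vertices are informed. This divides time into periods, each
of length at most $16\Lambda$ times the growth of $\Phi$ in it. When the last period begins we have $\Phi<2s$, so the earlier periods take
fewer than $32s\Lambda$ steps in total. The last one takes fewer than $4s\Lambda$ steps.
\end{proof}


\myparagraph{Schedules.}
A \emph{schedule} of length $L$ assigns to every vertex a subset of the steps $1,\ldots,L$. To \emph{run} it, each vertex
transmits everything it knows in its own steps and listens in the others. The same transmissions succeed in every run.
The schedule \emph{connects} $u$ to $v$ if $u=v$, or if a chain of successful transmissions at increasing times leads from $u$ to $v$.
In that case, each run delivers to $v$ whatever $u$ knew at its start.

An \emph{$r$-schedule} is a schedule that connects $u$ to $v$ whenever $d(u,v)\le r$. We say that the vertices \emph{have} a schedule
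if each of them knows its length and its own steps. For example, $\RoundRobin$, in which the labels $0,\ldots,N-1$ take turns,
is a $1$-schedule of length $N$. One run of an $n$-schedule completes gossiping.


\section{Warmup: Gossiping with a Common Sample}
\label{sec: warmup}

Our protocol builds $r$-schedules for $r=1,2,4,\ldots$. Running an $r$-schedule twice gives a $2r$-schedule, but doubling
the length each time is too expensive. In this section we show that, with the help of a random sample known to all vertices,
it suffices to \emph{append} $\tildeO(\ell^2 n)$ steps. Here $\ell\ge 4\log n$ is an integer that controls the failure probability.
The important feature is that every vertex can check its share of the required conditions by itself.

Fix $1\le r<n$. Let $B(v)=\braced{u\suchthat d(u,v)\le 2r}$. The \emph{view} of $v$, denoted $G_v$, is the labeled subgraph of $G$ induced by $B(v)$,
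with $v$ marked as its root. Let $\alpha=\ceil{16\ell n/r}$ and $\beta=32\ell(\ceil{\log n}+1)$. A \emph{sample} is a sequence
\[
\omega \;=\; (Q_1,\ldots,Q_\alpha;\ D_1,\ldots,D_\beta)
\]
of independent random subsets of $[N]$. Each $Q_i$ has density $1/(2n)$. For each $g=0,\ldots,\ceil{\log n}$,
exactly $32\ell$ of the sets $D_j$ have density $2^{-g-1}$.

The sets $Q_i$ will serve as sources of breadth-first searches, and the sets $D_j$ will resolve contention between consecutive layers.
Let $\delta_i(v)=\min\braced{d(z,v)\suchthat z\in Q_i\cap V}$, with $\delta_i(v)=\infty$ if $Q_i\cap V=\emptyset$.
If $1\le\delta_i(v)\le 2r$, let
\[
X_i(v) \;=\; \braced{u\in\inneighbors(v)\suchthat \delta_i(u)=\delta_i(v)-1},
\]
which is a non-empty set. We say that $\omega$ is \emph{good for $v$} if two conditions hold:
\begin{description}
\item[(G1)] For each $u\in B(v)$ with $d(u,v)>r$, some $Q_i$ isolates from $B(v)$ a vertex $z$ whose distance from $u$ in $G_v$ is at most $r$.
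\item[(G2)] For each $i$ with $1\le\delta_i(v)\le 2r$, some $D_j$ isolates an element from $X_i(v)$.
\end{description}

\begin{observation}\label{obs: local}
The view $G_v$ and the sample $\omega$ determine whether $\delta_i(v)\le 2r$, the value $\delta_i(v)$ if so, and whether $\omega$ is good for $v$.
\end{observation}

The reason is that all paths of length at most $2r$ that end in $v$ lie in $G_v$. In particular, $X_i(v)$ is the set of next-to-last vertices
of the shortest paths from $Q_i$ to $v$ in $G_v$.

\begin{lemma}\label{lem: sample good}
For each $v$, the probability that $\omega$ is not good for $v$ is at most $2^{-\ell-1}$.
\end{lemma}

\begin{proof}
Fix $u$ as in (G1). The first $r$ vertices of a shortest path from $u$ to $v$ are all valid choices of $z$.
By Observation~\ref{obs: isolation}, each $Q_i$ isolates one of them from $B(v)$ with probability at least $r/(4n)$.
So (G1) fails for $u$ with probability at most $e^{-\alpha r/(4n)}\le e^{-4\ell}$.

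Next, fix the sets $Q_1,\ldots,Q_\alpha$ and an index $i$ as in (G2). Choose $g$ with $2^{g-1}<|X_i(v)|\le 2^g$.
Each set of density $2^{-g-1}$ isolates an element from $X_i(v)$ with probability at least $1/8$.
So (G2) fails for $i$ with probability at most $(7/8)^{32\ell}\le e^{-4\ell}$.

The total failure probability is at most $(n+\alpha)e^{-4\ell}\le 18\ell n\,2^{-4\ell}$.
This is below $2^{-\ell-1}$, because $\ell\le 2^\ell$ and $36n\le n^4\le 2^\ell$.
\end{proof}

The steps that we append form the following schedule.

\begin{center}
\framebox{
\begin{minipage}{5in}
\begin{tabbing}
aa \= aa \= aa \= aa \= aa \= \kill
\textbf{Schedule} $\Relay(r,\omega)$ \\
\> \textbf{for} $i=1,\ldots,\alpha$ \textbf{do} \qquad (\emph{search $i$}) \\
\>\> \textbf{for} $t=1,\ldots,2r$ \textbf{do} \qquad (\emph{phase $t$}) \\
\>\>\> \textbf{for} $j=1,\ldots,\beta$ \textbf{do} \\
\>\>\>\> each vertex $u\in D_j$ with $\delta_i(u)=t-1$ transmits
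\end{tabbing}
\end{minipage}
}
\end{center}

Its length is $2r\alpha\beta=O(\ell^2 n\log n)$. By Observation~\ref{obs: local}, a vertex that knows $\omega$ and its view also knows its own steps.

\begin{lemma}\label{lem: doubling}
Let $\Sigma$ be an $r$-schedule and let $\omega$ be good for all vertices. Then $\Sigma$ followed by $\Relay(r,\omega)$ is a $2r$-schedule.
\end{lemma}

\begin{proof}
We first show that if $\delta_i(v)=t\le 2r$, then the first $t$ phases of search~$i$ connect to $v$ some vertex $z\in Q_i$ with $d(z,v)\le t$.
For $t=0$ take $z=v$. For $t\ge 1$, vertex $v$ listens throughout phase~$t$, and in step~$j$ of this phase its transmitting
in-neighbors are exactly those in $X_i(v)\cap D_j$. By (G2), $v$ hears some $u\in X_i(v)$. Since $\delta_i(u)=t-1$, the statement follows by induction.

Now let $d(u,v)\le 2r$. If $d(u,v)\le r$ then $\Sigma$ connects $u$ to $v$. Otherwise, (G1) gives $i$ and $z$ such that
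$Q_i\cap B(v)=\braced{z}$ and $d(u,z)\le r$. Then $\Sigma$ connects $u$ to $z$. Also $\delta_i(v)\le 2r$, so search~$i$ connects some vertex of
$Q_i\cap B(v)$ to $v$, and this vertex can only be $z$.
\end{proof}

With shared random bits and $\ell=\ceil{4\log n}$, these lemmas would lead to gossiping in time $\tildeO(n)$.
Our task is to find a sample that is good for all vertices deterministically.


\section{An Auxiliary Protocol for Missing Items}
\label{sec: missing item}

In an instance of the problem $\MI(k,\ell)$, each vertex $v$ holds a set $A_v\subseteq\braced{0,1}^\ell$ of \emph{items}, and the union
$A=\bigcup_{v\in V}A_v$ is promised to have fewer than $k$ elements. An item may be held by many vertices.
All vertices must output the same string $x\in\braced{0,1}^\ell\setminus A$.

We find the two halves of $x$ one after the other. It would be enough to find a first half $p$ that starts only a few items,
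but we cannot afford to count items. Instead, we copy almost every item to many vertices, and ask for a prefix $p$ such that no \emph{single vertex}
sees many items starting with $p$. Few prefixes violate this condition, so finding $p$ is a smaller instance of the same problem.
Because of the copying, few items start with $p$ in the whole network, so finding the second half is a smaller instance too.

Let $h=\ceil{\sqrt{\log n}\,}$ and $\lambda=2^h$. Define
\[
\ell_j \;=\; 2^{j-1}h \quad\text{for $j\ge 2$},
\qquad\qquad
s_j \;=\; \ceil{2n/\lambda^{j-2}} \quad\text{for $j\ge 3$}.
\]
Note that $\ell_j=2\ell_{j-1}$ and $s_j\le n$. For $j\ge 3$, the \emph{prefix} of a string of length $\ell_j$ is its first half, and
$\bar S_j$ denotes a $(\lambda^j,\lambda^{j-1}/2)$-selector over the universe $\braced{0,1}^{\ell_j}$.
By Lemma~\ref{lem: selectors}, we can take $\bar S_j$ of length $O(\lambda^{j+1}\ell_j)$. The protocol below solves $\MI(\lambda^j,\ell_j)$.

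\begin{center}
\framebox{
\begin{minipage}{5.8in}
\begin{tabbing}
aa \= aa \= aa \= aa \= aa \= \kill
\textbf{Protocol} $\FindMissing(j,(A_v)_{v\in V})$ \\
\> \textbf{if} $j=2$ \textbf{then} \\
\>\> \textbf{for} each $x\in\braced{0,1}^{\ell_2}$: run $\Spread(n)$, with the holders of $x$ as sources of message $x$ \\
\>\> each $v$ \textbf{returns} the first string that it neither holds nor received \\
\> \emph{Stage 1 (skipped if $s_j=1$):} \\
\>\> \textbf{for} each set $S$ of $\bar S_j$: run $\Spread(s_j)$, where each $v$ with $A_v\cap S\neq\emptyset$ \\
\>\>\> is a source and its message is the first item of $A_v\cap S$ \\
\> \emph{Stage 2:} \\
\>\> $A'_v \gets A_v\cup\braced{\text{items received by $v$ in Stage~1}}$ \\
\>\> $P_v \gets \braced{p \suchthat \text{at least $\lambda$ items of $A'_v$ have prefix $p$}}$ \\
\>\> $p \gets \FindMissing(j-1,(P_v)_{v\in V})$ \\
\> \emph{Stage 3:} \\
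\>\> $Y_v \gets \braced{y\suchthat py\in A_v}$ \\
\>\> $y \gets \FindMissing(j-1,(Y_v)_{v\in V})$ \\
\> \textbf{return} $py$
\end{tabbing}
\end{minipage}
}
\end{center}

\begin{lemma}\label{lem: missing time}
The running time of $\FindMissing$ at level $j\ge 2$ is $O(j\,\ell_j\lambda^3 n\log^2 n)$.
\end{lemma}

\begin{proof}
Denote this running time by $T_j$. As $2^{\ell_2}=\lambda^2$, we have $T_2=O(\lambda^2 n\log^2 n)$. Let $j\ge 3$.
If Stage~1 is executed then $s_j\ge 2$, so $s_j\le 4n/\lambda^{j-2}$, and this stage takes time
\[
O(\lambda^{j+1}\ell_j)\cdot O(s_j\log^2 n) \;=\; O(\ell_j\lambda^3 n\log^2 n).
\]
Thus $T_j\le 2T_{j-1}+O(\ell_j\lambda^3 n\log^2 n)$. Dividing by $\ell_j=2\ell_{j-1}$ gives
$T_j/\ell_j\le T_{j-1}/\ell_{j-1}+O(\lambda^3 n\log^2 n)$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem: missing correct}
For each $j\ge 2$, Protocol $\FindMissing$ at level $j$ solves $\MI(\lambda^j,\ell_j)$.
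\end{lemma}

\begin{proof}
We use induction on $j$. For $j=2$, Lemma~\ref{lem: spread} shows that every vertex learns exactly the set $A$.
Since $|A|<\lambda^2=2^{\ell_2}$, a missing string exists, and all vertices return the first one.

Let $j\ge 3$. By Lemma~\ref{lem: spread}(i), $A'_v\subseteq A$ for all $v$. Call an item \emph{common} if it belongs to $A'_v$ for at least
$\min(s_j,|V|)$ vertices $v$. We claim that
\begin{equation}\label{eqn: uncommon}
\text{fewer than $\lambda^{j-1}/2$ items of $A$ are not common.}
\end{equation}
If $s_j=1$ then all items are common. Otherwise, suppose that a set $S$ of $\bar S_j$ isolates an item $x$ from $A$.
In the call to $\Spread(s_j)$ for $S$ there is at least one source, and all sources have message $x$. So $x$ is common, by Lemma~\ref{lem: spread}(ii).
Now \eqref{eqn: uncommon} follows from the definition of $\bar S_j$.

Consider Stage~2. Each string in $P=\bigcup_v P_v$ is the prefix of at least $\lambda$ items of $A$, and an item has only one prefix.
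Hence $|P|\le |A|/\lambda<\lambda^{j-1}$. By the inductive assumption, all vertices obtain the same string $p\notin P$.

Consider Stage~3. Let $\mu$ be the number of common items with prefix $p$. Since $p\notin P$, each set $A'_v$ contains fewer than $\lambda$ of them.
Counting the pairs $(x,v)$ in which $x$ is such an item and $x\in A'_v$, we get $\mu\cdot\min(s_j,|V|)\le\lambda|V|$. Therefore
\[
\mu \;\le\; \max(\lambda,\ \lambda n/s_j) \;\le\; \lambda^{j-1}/2,
\]
where we used $j\ge 3$, $\lambda\ge 2$ and the definition of $s_j$. Together with \eqref{eqn: uncommon}, this shows that fewer than $\lambda^{j-1}$ items
of $A$ have prefix $p$. In other words, $Y=\bigcup_v Y_v$ has fewer than $\lambda^{j-1}$ elements.
By the inductive assumption, all vertices obtain the same string $y\notin Y$, and then $py\notin A$.
\end{proof}

At level $j=4h$ we have $\lambda^j=2^{4h^2}\ge n^4$, which gives the bound that we need.

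\begin{lemma}\label{lem: missing final}
For $\ell=2^{4h-1}h$, the problem $\MI(n^4,\ell)$ can be solved deterministically in time $\tildeO(2^{7h}n)$.
\end{lemma}


\section{Faster Protocol for Arbitrary Graphs}
\label{sec: main protocol}

In this section and the next one, $\ell\ge 4\log n$ is fixed, and $T$ is the running time of some deterministic protocol for $\MI(n^4,\ell)$.

\myitparagraph{Overview.}
By Section~\ref{sec: warmup}, each vertex rejects a tiny \emph{fraction} of all samples. To apply the missing item protocol, we need it to
reject a small \emph{number} of them. So we replace the sample space by a fixed table of $2^\ell$ samples, chosen so that every conceivable view
rejects fewer than $n^3$ entries. The indices of the rejected entries become the items.

\subsection{Agreeing on a Sample}
\label{subsec: agreeing}

\begin{lemma}\label{lem: agree}
Let $\Omega$ be a finite probability space, and let $\calF$ be a family of fewer than $2^{n^3}$ events, each of probability at most $2^{-\ell-1}$.
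Suppose that all vertices know $\Omega$ and $\calF$, and that each vertex $v$ holds an event $F_v\in\calF$.
Then, deterministically and in time $T$, the vertices can agree on an outcome $\omega\notin\bigcup_{v\in V}F_v$.
\end{lemma}

\begin{proof}
Draw outcomes $\omega_x\in\Omega$ independently, one for each $x\in\braced{0,1}^\ell$. For a fixed $F\in\calF$,
the probability that at least $n^3$ of them belong to $F$ is at most
\[
\binom{2^\ell}{n^3}\cdot 2^{-(\ell+1)n^3} \;\le\; 2^{-n^3}.
\]
By the union bound, there is a table $(\omega_x)_x$ in which every $F\in\calF$ contains $\omega_x$ for fewer than $n^3$ indices $x$.
The choice of this table depends only on $\Omega$, $\calF$, $n$ and $\ell$, so it requires no communication.

Vertex $v$ sets $A_v=\braced{x\suchthat\omega_x\in F_v}$. The union of these sets has fewer than $n^4$ elements.
The vertices solve this instance of $\MI(n^4,\ell)$, obtain a common index $x$, and output $\omega_x$.
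\end{proof}

\subsection{Main Protocol}
\label{subsec: main protocol}

The protocol starts from a $1$-schedule $\Sigma_1$ that the vertices have, with every vertex $v$ knowing $\inneighbors(v)$.
For $N=O(n)$ we let $\Sigma_1$ be $\RoundRobin$ and run it once. Larger values of $N$ are treated in Section~\ref{sec: large labels}.

\begin{center}
\framebox{
\begin{minipage}{5.5in}
\begin{tabbing}
aa \= aa \= aa \= aa \= aa \= \kill
\textbf{Protocol} $\DoublingGossip$ \\
\> obtain $\Sigma_1$ and the sets $\inneighbors(v)$;\ \ $r\gets 1$ \\
\> \textbf{while} $r<n$ \textbf{do} \\
\>\> run $\Sigma_r$ twice, so that each $v$ learns its view $G_v$ \\
\>\> using Lemma~\ref{lem: agree}, agree on a sample $\omega$ that is good for all vertices \\
\>\> $\Sigma_{2r}\gets\Sigma_r$ followed by $\Relay(r,\omega)$;\ \ $r\gets 2r$ \\
\> run $\Sigma_r$ to deliver the rumors
\end{tabbing}
\end{minipage}
}
\end{center}

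\myparagraph{Running time.}
Suppose that $\Sigma_1$ has length $O(\ell n\log n)$ and is obtained in time $O((T+\ell n)\log n)$. This is certainly true for $N=O(n)$.
There are $\ceil{\log n}$ iterations, and each appends $O(\ell^2 n\log n)$ steps to the schedule.
So every $\Sigma_r$ has length $O(\ell^2 n\log^2 n)$, and an iteration takes time $T+O(\ell^2 n\log^2 n)$.
The total is $O(T\log n+\ell^2 n\log^3 n)$.

\myparagraph{Correctness.}
We show by induction that the vertices have the schedule $\Sigma_r$ and that it is an $r$-schedule. This holds for $r=1$.
Assume it for some $r<n$.

After two runs of $\Sigma_r$, each vertex $v$ knows $\inneighbors(u)$ for all $u$ with $d(u,v)\le 2r$.
From these sets it computes $G_v$ by a backward breadth-first search.

Let $\Omega$ be the space of samples for this $r$. Let $\calF$ consist of the events ``$\omega$ is not good for $w$'',
where $w$ ranges over the vertices of all networks with at most $n$ vertices and labels in $[N]$.
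By Observation~\ref{obs: local}, such an event is determined by a rooted labeled graph with at most $n$ vertices. Hence
\[
|\calF| \;\le\; N(N+1)^n\,2^{n^2} \;<\; 2^{n^3}.
\]
By Lemma~\ref{lem: sample good}, each event in $\calF$ has probability at most $2^{-\ell-1}$. Every vertex knows its own event, because it knows its view.
Thus Lemma~\ref{lem: agree} applies, and the vertices agree on a sample $\omega$ that is good for all of them.
Each vertex can now compute its steps in $\Sigma_{2r}$, which is a $2r$-schedule by Lemma~\ref{lem: doubling}.

When the loop ends we have $r\ge n$, so the final run delivers every rumor to every vertex.

\smallskip
This proves Theorem~\ref{thm: reduction} for $N=O(n)$. To derive Theorem~\ref{thm: main} from Theorem~\ref{thm: reduction}, take
$\ell=2^{4h-1}h\ge 4h^2\ge 4\log n$ and $T=\tildeO(2^{7h}n)$ from Lemma~\ref{lem: missing final}. The running time becomes
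\[
\tildeO(2^{7h}n+2^{8h}n) \;=\; \tildeO\bigl(2^{8\sqrt{\log n}}\,n\bigr) \;=\; n\cdot 2^{O(\sqrt{\log n})}.
\]


\section{Gossiping with Large Labels}
\label{sec: large labels}

We assumed $N=O(n)$ only in order to use $\RoundRobin$ as $\Sigma_1$. The following lemma provides a substitute for any $N\le n^c$,
within the bounds required in Section~\ref{subsec: main protocol}. It thus completes the proofs of Theorems~\ref{thm: main} and~\ref{thm: reduction}.

\begin{lemma}\label{lem: large labels}
In time $O((T+\ell n)\log n)$, the vertices can learn their in-neighbors and obtain a $1$-schedule of length $O(\ell n\log n)$.
\end{lemma}

The difficulty is that a vertex cannot test a sample against in-neighbors that it has not yet discovered.
We let it test the sample against all possible sets of undiscovered in-neighbors at once, and ask only that half of them get through.

Let $M=8n(\ell+2+\ceil{\log 2N})=O(\ell n)$, and let $\bar R=(R_1,\ldots,R_M)$ be a sequence of independent random subsets of $[N]$ of density $1/(2n)$.
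For $K\subseteq[N]$ with $|K|\le n$, we say that $\bar R$ \emph{suits} $K$ if, for each non-empty $W\subseteq[N]\setminus K$ with $|K\cup W|\le n$,
it isolates more than half of the elements of $W$ from $K\cup W$.

\begin{observation}\label{obs: suits}
For each $K$, the probability that $\bar R$ does not suit $K$ is at most $2^{-\ell-1}$.
\end{observation}

To see this, note that if $\bar R$ does not suit $K$, then there are sets $Z\subseteq W$ with $|Z|\ge|W|/2$ such that no element of $Z$ is isolated from $K\cup W$.
There are at most $(2N)^w$ such pairs with $|W|=w$. By Observation~\ref{obs: isolation}, each of them has this property with probability at most $e^{-Mw/(8n)}$.
So the probability in question is at most
\[
\sum_{w\ge 1}(2N)^w\,2^{-w(\ell+2+\log 2N)} \;=\; \sum_{w\ge 1}2^{-w(\ell+2)} \;\le\; 2^{-\ell-1}.
\]

\begin{center}
\framebox{
\begin{minipage}{5.3in}
\begin{tabbing}
aa \= aa \= aa \= aa \= aa \= \kill
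\textbf{Procedure} $\LearnNeighbors$ \\
\> each $v$ sets $K_v\gets\braced{v}$ \\
\> \textbf{repeat} $\ceil{\log n}$ \textbf{times} \\
\>\> using Lemma~\ref{lem: agree}, agree on a sequence $\bar R$ that suits $K_v$ for all $v$ \\
\>\> \textbf{for} $i=1,\ldots,M$: the vertices in $R_i$ transmit their labels \\
\>\> each $v$ adds to $K_v$ the labels received in this \textbf{for} loop \\
\> $\Sigma_1\gets$ the concatenation of all the sequences $\bar R$
\end{tabbing}
\end{minipage}
}
\end{center}

\myparagraph{Analysis.}
There are at most $(N+1)^n<2^{n^3}$ possible sets $K$, so by Observation~\ref{obs: suits} we may apply Lemma~\ref{lem: agree}
to the events ``$\bar R$ does not suit $K$''. The procedure takes $\ceil{\log n}(T+M)$ steps, and $\Sigma_1$ has length $\ceil{\log n}M$.

Fix a vertex $v$ and an iteration, and let $W=\inneighbors(v)\setminus K_v$. Then $K_v\cup W=\braced{v}\cup\inneighbors(v)$.
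If $R_i$ isolates some $u\in W$ from this set, then in step~$i$ vertex $v$ listens and $u$ is its only transmitting in-neighbor, so $v$ hears $u$.
As $\bar R$ suits $K_v$, the size of $W$ is at least halved. Initially $|W|<n$, so $W$ is empty after $\ceil{\log n}$ iterations.
Thus $v$ learns $\inneighbors(v)$, and it hears each in-neighbor in some step of $\Sigma_1$. This makes $\Sigma_1$ a $1$-schedule and
proves Lemma~\ref{lem: large labels}.


\section{Final Comments}
\label{sec: final comments}

The main remaining question is whether gossiping is possible in time $\tildeO(n)$. Our method does not reach this bound.
Protocol $\FindMissing$ makes two recursive calls at each of its $\Theta(\log n/\log\lambda)$ levels and has an overhead polynomial in $\lambda$,
so no choice of $\lambda$ brings the extra factor below $2^{\Theta(\sqrt{\log n})}$.
By Theorem~\ref{thm: reduction}, it is enough to study this question for the missing item problem, whichever way the answer goes.
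For graphs of very small degree, such as polylogarithmic, the $\tildeO(\Delta n)$ bound of~\cite{GRX04} and the
$\tildeO(\Delta^{1/2}n)$ bound of~\cite{WuChrobak26} remain better than ours.

The improvement is asymptotic, and we made no attempt to optimize the constant in the exponent.
The protocol also relies on unrestricted local computation: the table in Lemma~\ref{lem: agree} has superpolynomial size and
is obtained by the probabilistic method. Can time $n^{1+o(1)}$ be achieved with local computations that take polynomial time?

Finally, agreeing on a sample requires strong connectivity. Our approach therefore does not apply to information gathering in general directed graphs,
for which the best bound we know of is still $\tildeO(n^{3/2})$~\cite{CCG21}.


\end{document}
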